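\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\gr}{graph}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator*{\esssup}{ess\,sup}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\NN{\mathbb{N}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
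\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}

\title{Quasihomomorphisms from lattices into rank metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A map $f$ from a group to $\GL_n(K)$ is a \emph{$c$-quasihomomorphism} if $f(xy)-f(x)f(y)$ always has rank at most $c$. We prove that on an irreducible lattice in a semisimple group $G$ of rank at least two, every such map is within rank $Cc$ of a representation of dimension $n+6c$. The constant $C$ is determined by $G$ alone, the field $K$ is arbitrary, and the lattice may be cocompact. This answers a question of Bachner, as well as the analogue for these lattices of a question of Kazhdan and Ziegler. We also show that stability fails in rank one, and so determine which lattices in semisimple Lie groups are stable.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a group and let $H$ be a group with a bi-invariant metric. One calls $f:\Gamma\to H$ a $c$-quasihomomorphism when $f(xy)$ and $f(x)f(y)$ are never more than $c$ apart. Ulam's stability problem \cite[Chapter 6]{Ulam} asks whether such an $f$ must stay uniformly close to a homomorphism. When $H$ runs through a family of matrix groups, one wants a bound that does not involve the size of the matrices.

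For $H=\RR$, lattices in semisimple Lie groups show a well-known dichotomy. In rank one they have many nontrivial quasimorphisms \cite{Fujiwara}, while irreducible lattices of higher rank have none, by a theorem of Burger and Monod \cite{BM}. Part of this picture has been extended to nonabelian targets. For unitary groups with the operator norm, stability holds for amenable groups \cite{Kazhdan}, for $\SL_d(\ZZ)$ with $d\geq3$ \cite{BOT}, and for a large class of higher rank lattices \cite{GLMR}. For symmetric groups with the Hamming metric, Becker and Chapman \cite{BC} proved stability of amenable groups and of $\SL_d(\ZZ)$, $d\geq 3$, provided that a few points may be added to the permuted set; see \cite{AM} for certain cocompact lattices.

The literature on the rank metric $\rk(A-B)$ is much smaller. One reason is that averaging, on which the results above depend, destroys low rank. Kazhdan and Ziegler \cite{KZ} asked whether a map $\ZZ\to\CC^{n\times n}$ that is additive up to bounded rank is close to an additive map, and proved an analogue for vector spaces over finite prime fields. Draisma, Eggermont, Seynnaeve, Tairi and Ventura \cite{DESTV} gave a positive answer for diagonal matrices, and symmetric matrices with $c=1$ are treated in \cite{STV}. The multiplicative problem, which concerns $H=\GL_n(K)$, was studied by Bachner \cite{Bachner}. He showed that higher rank lattices are not stable if the dimension has to be preserved, and that groups with a nonabelian free quotient are not stable even if it may grow. He left the following question open.

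\begin{question}\label{q}
Let $\Gamma$ be an irreducible lattice in a semisimple Lie group of rank at least two. Is $\Gamma$ flexibly stable over $\CC$, in the sense defined below?
\end{question}

To our knowledge this has not been decided for any such lattice, not even for $\SL_3(\ZZ)$. We give a positive answer for all of them, over every field and with a linear bound. We also allow nonarchimedean factors.

\begin{definition}
Let $K$ be a field. For $n\leq n'$ we embed $\GL_n(K)$ into $\GL_{n'}(K)$ by $g\mapsto g\oplus1$. A map $f:\Gamma\to\GL_n(K)$ is a \emph{$c$-quasihomomorphism} if
\[ \forall x,y\in\Gamma:\qquad \rk(f(xy)-f(x)f(y))\leq c. \]
The group $\Gamma$ is (uniformly) \emph{flexibly stable} over $K$ if for each $\varepsilon>0$ there is a $\delta>0$ with the following property. For every $n$ and every $\delta n$-quasihomomorphism $f:\Gamma\to\GL_n(K)$, there are $n'\in[n,(1+\varepsilon)n]$ and a homomorphism $\rho:\Gamma\to\GL_{n'}(K)$ with $\rk(f(x)-\rho(x))\leq\varepsilon n$ for all $x$.
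\end{definition}

\begin{definition}\label{def:hr}
A \emph{semisimple group} is a nontrivial product $G=G_0\times G_1\times\dots\times G_s$ of the following kind. The group $G_0$ is a connected semisimple Lie group with finite centre and no compact factors, possibly trivial. For $i\geq 1$, the group $G_i$ consists of the rational points of a simply connected, absolutely almost simple, isotropic group over a nonarchimedean local field. The \emph{simple factors} of $G$ are those of $G_0$ together with $G_1,\dots,G_s$.

A lattice $\Gamma\subseteq G$ has \emph{higher rank} if, for each simple factor of rank one, the product $G'$ of the remaining simple factors satisfies $\overline{\Gamma G'}=G$.
\end{definition}

\begin{example}
If $G$ has no factor of rank one, then all its lattices have higher rank. If $G$ has total rank at least two, then so do all its irreducible lattices, that is, those whose product with each simple factor is dense. Examples are $\SL_d(\ZZ)$ and $\SL_d(\mathbb{F}_q[t])$ for $d\geq3$, $\mathrm{Sp}_{2d}(\ZZ)$ for $d\geq2$, $\SL_2(\ZZ[\sqrt2])$, $\SL_2(\ZZ[1/p])$, and all cocompact lattices in $\SL_3(\RR)$.
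\end{example}

\begin{theorem}[Main Theorem]\label{main}
For every semisimple group $G$ there is a constant $C=C(G)$ with the following property. Let $\Gamma\subseteq G$ be a lattice of higher rank, $K$ a field, $n,c\in\NN$, and $f:\Gamma\to\GL_n(K)$ a $c$-quasihomomorphism. Then there is a homomorphism $\rho:\Gamma\to\GL_{n+6c}(K)$ such that
\[ \forall x\in\Gamma:\qquad \rk(f(x)-\rho(x))\leq Cc. \]
In particular, $\Gamma$ is flexibly stable over every field.
\end{theorem}

\begin{remark}
By the result of Bachner mentioned above, $n+6c$ cannot be replaced by $n$. The bound cannot be sublinear in $c$ either, since every map into $\GL_c(K)$ is a $c$-quasihomomorphism.
\end{remark}

For additive maps no extra dimensions are needed. Thus the question of Kazhdan and Ziegler has a positive answer when $\ZZ$ is replaced by a lattice of higher rank. The last sentence of the following corollary is the analogue of the theorem of \cite{DESTV} on Hamming metrics. Recall that lattices in connected Lie groups are finitely generated.

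\begin{corollary}
Let $\Gamma$ be a finitely generated lattice of higher rank. There is a constant $C'=C'(\Gamma)$ such that, for every field $K$ and every $f:\Gamma\to K^{n\times n}$ with $\rk(f(xy)-f(x)-f(y))\leq c$ for all $x,y$, some homomorphism $h:\Gamma\to(K^{n\times n},+)$ satisfies
\[ \forall x\in\Gamma:\qquad \rk(f(x)-h(x))\leq C'c. \]
If $f$ takes diagonal values, then so does $h$.
\end{corollary}

\begin{proof}
Let $s_1,\dots,s_k$ generate $\Gamma$, and let $F:K^k\to K^{n\times n}$ be linear with $F(e_i)=f(s_i)$. Each relation among the $s_i$ has a vector of exponent sums in $\ZZ^k$, and finitely many relations suffice to generate the group of all these vectors. Let $\Lambda\subseteq K^k$ be their span. Expanding $f$ along the finitely many relations shows that all matrices in $F(\Lambda)$ have rank $O_\Gamma(c)$. If $p$ is a projection of $K^k$ with kernel $\Lambda$, then $s_i\mapsto F(pe_i)$ extends to a homomorphism $h$, with values in the span of the $f(s_i)$, and $\rk(f(s_i)-h(s_i))=O_\Gamma(c)$.

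Apply Theorem~\ref{main} to
\[ x\mapsto\begin{pmatrix}1&f(x)-h(x)\\0&1\end{pmatrix}. \]
The resulting $\rho$ has $\rk(\rho(s_i)-1)=O_\Gamma(c)$ for all $i$, so it is trivial on a subspace of codimension $O_\Gamma(c)$. Hence $\rho(x)-1$, and with it $f(x)-h(x)$, has rank $O_\Gamma(c)$ for all $x$.
\end{proof}

The assumption on the rank is necessary. The next theorem extends Bachner's result on free groups, and applies also to many groups with property (T).

\begin{theorem}\label{converse}
Let $\Gamma$ be a finitely generated group with an acylindrically hyperbolic quotient. There is an $\varepsilon>0$ such that, for every field $K$ and every $n$, some $27$-quasihomomorphism $f:\Gamma\to\GL_{2n}(K)$ satisfies $\max_x\rk(f(x)-\rho(x))\geq\varepsilon n$ for all $n'\geq 2n$ and all homomorphisms $\rho:\Gamma\to\GL_{n'}(K)$.
\end{theorem}

\begin{corollary}
Let $K$ be a field and $G$ a connected semisimple Lie group with finite centre and no compact factors. A lattice in $G$ is flexibly stable over $K$ if and only if it has higher rank.
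\end{corollary}

\begin{proof}
One direction is Theorem~\ref{main}. If $\Gamma$ does not have higher rank, then its image in some simple quotient $G/G'$ of rank one is not dense. By Borel's density theorem the Lie algebra of the closure of this image is an ideal, so the image is discrete. It is therefore a lattice of rank one, hence acylindrically hyperbolic, and Theorem~\ref{converse} applies.
\end{proof}

The proof of the Main Theorem rests on two auxiliary results. In Section~\ref{sec:cocycle} we show that a quasihomomorphism on any countable group is close to an exact cocycle over any amenable action; here averaging is replaced by minimizing a submodular energy. In Section~\ref{sec:lifts} we show that in higher rank, compatible cocycles of two opposite parabolic subgroups give a cocycle of a covering group of $G$. Section~\ref{sec:proof} combines the two. The outline (induce to $G$, use amenability of a minimal parabolic subgroup, then apply Mautner's lemma) is that of Burger and Monod \cite{BM}, and was brought to stability problems in \cite{GLMR}. Section~\ref{sec:rankone} proves Theorem~\ref{converse}.

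\section{Quasihomomorphisms are almost cocycles}\label{sec:cocycle}

In this section $\Gamma$ is any countable group, $K$ is a countable field, $V=K^n$, and $f:\Gamma\to\GL(V)$ is a $c$-quasihomomorphism for an integer $c\geq1$. We write $O(c)$ for a quantity bounded by an absolute constant times $c$.

A standard probability space $B$ with a measure class preserving action of $\Gamma$ is \emph{amenable} if there is a positive, unital, $L^\infty(B)$-linear, $\Gamma$-equivariant map
\[ \cM:L^\infty(\Gamma\times B)\to L^\infty(B). \]
This is equivalent to Zimmer's definition \cite{AEG}. If $\Gamma$ is a lattice in $G$ and $P\subseteq G$ is a closed amenable subgroup, then $G/P$ is an amenable $\Gamma$-space \cite[Section 4.3]{Zimmer}.

\begin{prop}\label{cocycle}
Let $B$ be an amenable $\Gamma$-space. After removing an invariant null set from $B$, there is a measurable map $\beta:\Gamma\times B\to\GL_{n+6c}(K)$ such that for all $\gamma,\gamma'\in\Gamma$ and $b\in B$,
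\[ \beta(\gamma'\gamma,b)=\beta(\gamma',\gamma b)\beta(\gamma,b)\qquad\text{and}\qquad\rk(\beta(\gamma,b)-f(\gamma))=O(c). \]
\end{prop}

To prove this, we attach to each mean on $\Gamma$, invariant or not, a vector space close to $V$ that is unique up to a unique isomorphism. The construction involves $f$ only through the translation invariant function $(x,y)\mapsto f(x^{-1}y)$, and the cocycle identity will come from uniqueness. The tools are modelled on Harder--Narasimhan filtrations \cite{HN} and on tilting at a torsion pair \cite{HRS}, but we need only linear algebra.

On the subspaces of a finite-dimensional space $W$ we use the metric
\[ d(A,A'):=\dim A+\dim A'-2\dim(A\cap A'). \]
If $W_0\subseteq W$ and $q:W\to W/W_0$ is the quotient map, then $q(A\cap A')\subseteq qA\cap qA'$, and so
\begin{equation}\label{eq:exact}
d(A\cap W_0,A'\cap W_0)+d(qA,qA')\leq d(A,A').
\end{equation}
For linear maps $p,p'$ and invertible maps $g,g'$ we also have
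\begin{equation}\label{eq:graph}
d(\gr p,\gr p')=2\rk(p-p'),\qquad d(gA,g'A)\leq2\rk(g-g').
\end{equation}
A real function $\delta$ on subspaces is \emph{supermodular} if $\delta(A\cap A')+\delta(A+A')\geq\delta(A)+\delta(A')$ for all $A,A'$. An example is $A\mapsto\dim(A\cap S)-t\dim A$, for any subspace $S$ and $t\in\RR$.

\begin{lemma}\label{max}
A bounded supermodular function $\delta$ attains its supremum, and there is a largest subspace at which it does so.
\end{lemma}

\begin{proof}
Let $s=\sup\delta$, and let $k$ be the largest dimension in which the supremum of $\delta$ is $s$. Choose $\varepsilon>0$ with $\delta\leq s-2\varepsilon$ in all larger dimensions. Two distinct $k$-dimensional subspaces with $\delta>s-\varepsilon$ would have a sum with $\delta>s-2\varepsilon$. So there is only one such subspace, and it is a maximizer. Finally, a sum of maximizers is a maximizer.
\end{proof}

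Fix a \emph{mean} $m$ on $\Gamma$, that is, a positive unital linear functional on $\ell^\infty(\Gamma)$. We write $m_xF(x)$ for $m(F)$. Iterated means are taken in the order written and are never interchanged. A family $(A_x)_{x\in\Gamma}$ of subspaces of $W$ is called
\begin{align*}
&\text{\emph{$t$-small} if}&m_x\dim(A\cap A_x)&\leq t\dim A&&\text{for all }A\subseteq W,\\
&\text{\emph{$t$-large} if}&m_x\codim(A+A_x)&\leq t\codim A&&\text{for all }A\subseteq W.
\end{align*}

\begin{lemma}\label{families}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item A $t$-small family stays $t$-small when intersected with a subspace, and a $t$-large family stays $t$-large when mapped to a quotient. Both properties are preserved by direct sums.
\item Let $(A_x)$ be any family, and let $T$ maximize $m_x\dim(T\cap A_x)-t\dim T$. Then $(T\cap A_x)$ is $(1-t)$-large in $T$, and the image of $(A_x)$ in $W/T$ is $t$-small.
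\item The number $m_xm_y\,d(A_x,A_y)$ is at least $m_x\dim A_x$ if $(A_x)$ is $\frac12$-small, and at least $m_x\codim A_x$ if $(A_x)$ is $\frac12$-large.
\end{enumerate}
\end{lemma}

\begin{proof}
The first sentence of (i) is immediate. For $A\subseteq W\oplus W'$, put $A_1=A\cap W$ and let $A_2$ be the projection of $A$ to $W'$. Then $\dim A=\dim A_1+\dim A_2$, and the claim on direct sums follows from
\begin{align*}
\dim(A\cap(A_x\oplus A_x'))&\leq\dim(A_1\cap A_x)+\dim(A_2\cap A_x'),\\
\codim(A+(A_x\oplus A_x'))&\leq\codim_W(A_1+A_x)+\codim_{W'}(A_2+A_x').
\end{align*}

In (ii), $T$ exists by Lemma~\ref{max}. For $A\subseteq T$, the codimension of $A+(T\cap A_x)$ in $T$ is $\dim(T/A)-\dim(T\cap A_x)+\dim(A\cap A_x)$. By maximality its mean is at most $(1-t)\dim(T/A)$. For $A\supseteq T$, the intersection of $A/T$ with the image of $A_x$ has dimension $\dim(A\cap A_x)-\dim(T\cap A_x)$, whose mean is at most $t\dim(A/T)$.

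For (iii), fix $x$. In the small case,
\[ m_y\,d(A_x,A_y)=\dim A_x+m_y\dim A_y-2m_y\dim(A_x\cap A_y)\geq m_y\dim A_y. \]
In the large case use $d(A,A')=\codim A+\codim A'-2\codim(A+A')$ instead.
\end{proof}

\begin{definition}
A \emph{frame} $a=(W,(R_x)_{x\in\Gamma})$ consists of a finite-dimensional space $W$ and subspaces $R_x\subseteq W\oplus V$. We think of $R_x$ as a partially defined, multivalued map $W\to V$. Its \emph{kernel} is $N_x:=R_x\cap W$, and its \emph{domain} $D_x$ is the projection of $R_x$ to $W$. The frame is \emph{$t$-balanced} if $(N_x)$ is $t$-small and $(D_x)$ is $t$-large; \emph{balanced} means $\frac12$-balanced. We let linear maps on $W$ or on $V$ act on the corresponding summand of $W\oplus V$, and define
\begin{align*}
\kappa(a)&:=m_xm_y\,d(R_x,f(x^{-1}y)R_y),\\
E(a)&:=6\kappa(a)-\dim W,\\
\ell(a)&:=m_x\dim R_x-\tfrac12\dim W.
\end{align*}
\end{definition}

For $z\in\Gamma$, the frame $a_z:=(V,(\gr f(x^{-1}z))_x)$ is balanced, and $\kappa(a_z)\leq2c$ by \eqref{eq:graph}. We build further frames as follows. For $T\subseteq W$, intersecting each $R_x$ with $T\oplus V$ gives a frame $a|_T$ on $T$, and projecting it gives a frame $a/T$ on $W/T$. For two frames $a,a'$ and a subspace $T\subseteq W\oplus W'$, consider the $\GL(V)$-equivariant exact sequence
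\begin{equation}\label{eq:seq}
0\to T\oplus V\to(W\oplus V)\oplus(W'\oplus V)\to\bigl((W\oplus W')/T\bigr)\oplus V\to0,
\end{equation}
with maps $(w,w',v)\mapsto(w,v,w',v)$ and $(w,v,w',v')\mapsto((w,w')+T,v-v')$. The preimages of the spaces $R_x\oplus R_x'$ form a frame $a\wedge_Ta'$ on $T$, and their images form a frame $a\vee_Ta'$ on $(W\oplus W')/T$.

Let $\cO$ be the set of frames obtained from the $a_z$ by finitely many of these four operations. It is countable and does not depend on $m$. Let $e$ be the infimum of $E$ over the balanced frames in $\cO$.

If $a$ is balanced, then \eqref{eq:exact} and Lemma~\ref{families}(iii) give
\begin{equation}\label{eq:kerdom}
m_x\dim N_x\leq\kappa(a),\qquad m_x\codim D_x\leq\kappa(a).
\end{equation}
Since $\dim D_x\leq\dim R_x\leq n+\dim N_x$, a balanced frame also satisfies
\begin{equation}\label{eq:bounds}
0\leq\ell(a)\leq n,\qquad\dim W\leq n+2\kappa(a),\qquad E(a)\geq4\kappa(a)-n.
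\end{equation}
Together with $E(a_z)\leq12c-n$, this shows that $-n\leq e\leq12c-n$.

\begin{lemma}\label{uncross}
For balanced $a,a'$ there is a $T$ such that $a^\wedge=a\wedge_Ta'$ and $a^\vee=a\vee_Ta'$ are balanced, and
\[ E(a^\wedge)+E(a^\vee)\leq E(a)+E(a'),\qquad\ell(a^\wedge)+\ell(a^\vee)=\ell(a)+\ell(a'). \]
\end{lemma}

\begin{proof}
The two formulas hold for every $T$, by \eqref{eq:seq} and \eqref{eq:exact}. Put
\[ S_x:=\{(w,w')\mid\exists v:\ (w,v)\in R_x,\ (w',v)\in R_x'\}. \]
The frame $a^\wedge$ has kernels $T\cap(N_x\oplus N_x')$ and domains $T\cap S_x$. The kernels and domains of $a^\vee$ are the images modulo $T$ of $S_x$ and of $D_x\oplus D_x'$, respectively. Take $T$ as in Lemma~\ref{families}(ii) for the family $(S_x)$ and $t=\frac12$. Then both frames are balanced, by parts (i) and (ii) of that lemma.
\end{proof}

Frames of nearly minimal energy are better balanced than required, and they are close to $V$.

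\begin{lemma}\label{gap}
Let $a\in\cO$ be balanced with $E(a)<e+1$. Then:
\begin{enumerate}[label=(\roman*)]
\item $a$ is $\frac13$-balanced;
\item $n-12c\leq\dim W\leq n+6c$;
\item some linear map $p:W\to V$ has $\dim\ker p=O(c)$ and $m_y\,d(\gr p,f(y)R_y)=O(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $T$ as in Lemma~\ref{families}(ii) for $(N_x)$ and $t=\frac13$. Then $a/T$ is balanced, its kernels are $\frac13$-small, and $m_x\dim(T\cap N_x)\geq\frac13\dim T$. The family $(T\cap N_x)$ is $\frac12$-small. So \eqref{eq:exact} for $T\oplus0\subseteq W\oplus V$, together with Lemma~\ref{families}(iii), gives $\kappa(a)\geq\kappa(a/T)+\frac13\dim T$. Hence $e\leq E(a/T)\leq E(a)-\dim T$. This forces $T=0$, so $(N_x)$ is $\frac13$-small.

Next take $T$ for $(D_x)$ and $t=\frac23$. Then $a|_T$ is balanced and its domains are $\frac13$-large. The image of $(D_x)$ in $W/T$ is $\frac12$-large; it is also $\frac23$-small, so its mean codimension is at least $\frac13\codim T$. Now \eqref{eq:exact} for $T\oplus V\subseteq W\oplus V$ gives $\kappa(a)\geq\kappa(a|_T)+\frac13\codim T$. Hence $e\leq E(a|_T)\leq E(a)-\codim T$. This forces $T=W$, so $(D_x)$ is $\frac13$-large.

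(ii) We have $E(a)<12c-n+1$. This gives the lower bound. By \eqref{eq:bounds} it also gives $\kappa(a)<3c+\frac14$, and then the upper bound.

(iii) By \eqref{eq:kerdom} there is an $x$ with
\[ m_y\,d(R_x,f(x^{-1}y)R_y)+\dim N_x+\codim D_x\leq3\kappa(a)+1=O(c). \]
Choose a linear $p_0:W\to V$ with $(w,p_0w)\in R_x$ for all $w\in D_x$. Then $D_x\cap\ker p_0\subseteq N_x$, so $\dim\ker p_0=O(c)$. The spaces $R_x$ and $\gr p_0$ have dimension at most $n+O(c)$, and their intersection has dimension at least $\dim D_x\geq n-O(c)$. So they are at distance $O(c)$. By \eqref{eq:graph}, the map $p:=f(x)p_0$ is as required.
\end{proof}

The infimum $e$ need not be attained, and we also have to break ties. Let $\ell^*(\varepsilon)$ be the supremum of $\ell(a)$ over the balanced $a\in\cO$ with $E(a)<e+\varepsilon$, and let $\ell^*:=\inf_{\varepsilon>0}\ell^*(\varepsilon)$. Let $k\geq2$ be the least integer with $\ell^*(2/k)<\ell^*+\frac1{20}$. We call a balanced frame $a\in\cO$ \emph{optimal} for $m$ if
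\[ E(a)<e+\tfrac1k\qquad\text{and}\qquad\ell(a)>\ell^*-\tfrac1{20}. \]
Optimal frames exist, because $\ell^*(1/k)\geq\ell^*$.

\begin{lemma}\label{unique}
If $a,a'$ are optimal, then there is an isomorphism $h:W\to W'$ with $m_x\,d(hR_x,R_x')<\frac15$. No other isomorphism $h'$ satisfies $m_x\,d(h'R_x,R_x')<\frac25$.
\end{lemma}

\begin{proof}
Take $T,a^\wedge,a^\vee$ from Lemma~\ref{uncross}. Both new frames have energy at least $e$, hence less than $e+2/k$. So all four frames are $\frac13$-balanced, and
\[ \ell(a)-\ell(a^\wedge)=\ell(a^\vee)-\ell(a')<\tfrac1{10}. \]
Let $q:T\to W$ be the projection, with kernel $A$ and image $I$. It induces maps $R_x^\wedge\to R_x$. Such a map has kernel $A\cap N_x^\wedge$, and its cokernel surjects onto $(I+D_x)/I$. Therefore
\[ m_x(\dim R_x-\dim R_x^\wedge)\geq\tfrac23\codim I-\tfrac13\dim A. \]
As $\dim W-\dim T=\codim I-\dim A$, we obtain $\ell(a)-\ell(a^\wedge)\geq\frac16(\codim I+\dim A)$. So $q$ is an isomorphism, and $m_x\,d(qR_x^\wedge,R_x)=\ell(a)-\ell(a^\wedge)<\frac1{10}$. The same holds for the projection $q':T\to W'$, and we put $h:=q'q^{-1}$.

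Suppose that $h'$ satisfies the second inequality, and put $g:=h^{-1}h'$. The codimension $s_x$ of $R_x\cap g^{-1}R_x$ in $R_x$ is $\frac12d(gR_x,R_x)$, so $m_xs_x<\frac3{10}$. If $(w,v)$ lies in this intersection, then $(g-1)w\in N_x$. With $r:=\rk(g-1)$, this gives
\[ \dim(\im(g-1)\cap N_x)\geq\dim(g-1)D_x-s_x=r-\codim(\ker(g-1)+D_x)-s_x. \]
Taking means, we find $\frac r3\geq r-\frac r3-m_xs_x$. So $r<1$ and $h'=h$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cocycle}]
The group $\Gamma$ acts on frames by $\gamma a:=(W,(R_{\gamma^{-1}x})_x)$. This action commutes with the four operations and sends $a_z$ to $a_{\gamma z}$, so it preserves $\cO$.

We first attach a mean to each point of $B$. Consider the following functions of $y\in\Gamma$:
\[ \dim R_y,\quad\dim(A\cap N_y),\quad\codim(A+D_y),\quad d(S,f(x^{-1}y)R_y),\quad d(hR_y,R_y'). \]
Here $a,a'\in\cO$, $A\subseteq W$, $S\subseteq W\oplus V$, $x\in\Gamma$, and $h:W\to W'$ is an isomorphism. There are countably many of them, and we regard them as functions on $\Gamma\times B$. Add the constant $1$ and the functions
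\[ F_a(x,b):=\cM\bigl(y\mapsto d(R_x,f(x^{-1}y)R_y)\bigr)(b),\qquad a\in\cO, \]
and let $\mathcal F$ be the $\QQ$-span of all translates of all these functions. As $\mathcal F$ is countable, we can remove an invariant null set so that $F\mapsto\cM(F)(b)$ is $\QQ$-linear and equivariant on $\mathcal F$ at every $b$, and satisfies $\cM(F)(b)\leq\sup_xF(x,b)$. By the Hahn--Banach theorem there are means $m^b$ with $m^b_xF(x,b)=\cM(F)(b)$ for all $F\in\mathcal F$. These numbers are measurable in $b$, and
\[ m^{\gamma b}_xF(x,\gamma b)=m^b_xF(\gamma x,\gamma b)\qquad(F\in\mathcal F). \]
In particular $F_{\gamma a}(\gamma x,\gamma b)=F_a(x,b)$. It follows that being balanced, and the values of $E$ and $\ell$, depend measurably on $b$ and are invariant under $(a,b)\mapsto(\gamma a,\gamma b)$. The same is then true of being optimal for $m^b$.

For each $b$, choose a frame $a(b)=(W_b,(R^b_x))$ that is optimal for $m^b$, and a map $p_b:W_b\to V$ as in Lemma~\ref{gap}(iii). All choices are from countable sets, so taking the first admissible element in an enumeration makes them measurable. Both $a(b)$ and $\gamma^{-1}a(\gamma b)$ are optimal for $m^b$. So Lemma~\ref{unique} gives isomorphisms $h(\gamma,b):W_b\to W_{\gamma b}$, measurable in $b$, with
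\[ m^b_y\,d\bigl(h(\gamma,b)R^b_y,R^{\gamma b}_{\gamma y}\bigr)<\tfrac15. \]
The triangle inequality and the uniqueness in that lemma yield $h(\gamma'\gamma,b)=h(\gamma',\gamma b)h(\gamma,b)$. Writing $h=h(\gamma,b)$, we have by \eqref{eq:graph}, for every $y$,
\begin{align*}
2\rk(p_{\gamma b}h-f(\gamma)p_b)\leq{}&d(\gr p_{\gamma b},f(\gamma y)R^{\gamma b}_{\gamma y})+d(R^{\gamma b}_{\gamma y},hR^b_y)\\
&+2c+d(f(y)R^b_y,\gr p_b).
\end{align*}
Applying $m^b_y$ shows that the left-hand side is $O(c)$.

Finally, put $n'=n+6c$. We have $\dim W_b\leq n'$ and $\rk p_b\geq n'-O(c)$. So we can measurably choose isomorphisms $q_b:W_b\oplus K^{n'-\dim W_b}\to K^{n'}$ that differ from $p_b\oplus0$ in rank $O(c)$. Then $\beta(\gamma,b):=q_{\gamma b}(h(\gamma,b)\oplus1)q_b^{-1}$ has both required properties.
\end{proof}

\section{Lifts of parabolic subgroups almost extend}\label{sec:lifts}

From now on $\Gamma$ is a lattice of higher rank in a semisimple group $G$. The field $K$ is still countable.

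Let $A\subseteq G$ be the product of maximal split tori of the $G_i$, where for $G_0$ we take the connected group $A$ of an Iwasawa decomposition. Let $Z$ be the centralizer of $A$, and let $P^\pm=Z\ltimes U^\pm$ be opposite minimal parabolic subgroups. We say that $a$ \emph{contracts} a subgroup if $a^jua^{-j}\to1$ as $j\to\infty$ for each of its elements $u$. We use the following known facts. For the first three, see \cite[Chapter VII]{Knapp}, \cite[Chapter I]{Margulis} and \cite[Section 6]{BT}.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The spaces $Z/A$ and $G/P^\pm$ are compact, and $Z$ and $P^\pm$ are amenable. Each of $U^\pm$ is contracted by an element of $A$, and together they generate $G$. Multiplication maps $U^-\times Z\times U^+$ homeomorphically onto a dense open set $\Omega\subseteq G$.
\item\label{F2} Each simple root $\alpha$ determines a Levi subgroup $L_\alpha\supseteq Z$ of semisimple rank one, and opposite unipotent radicals $N_\alpha^\pm$ normalized by $L_\alpha$. With $U_\alpha^\pm:=U^\pm\cap L_\alpha$ we have $U^\pm=U_\alpha^\pm\ltimes N_\alpha^\pm$, and $\Omega_\alpha:=U_\alpha^-ZU_\alpha^+$ is dense and open in $L_\alpha$. The group $G$ is generated by $P^-$ and the groups $U_\alpha^+$.
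\item\label{F3} Some $a_\alpha\in A$ is central in $L_\alpha$ and contracts $N_\alpha^+$, while $a_\alpha^{-1}$ contracts $N_\alpha^-$. The two groups $N_\alpha^\pm$ generate $G$, unless $\alpha$ belongs to a simple factor of rank one, in which case they generate the product $G'$ of the other simple factors.
\item\label{F4} Call a topological central extension of $G$ a \emph{covering} if it is locally compact and second countable and has discrete kernel. There is a perfect covering $\tilde G\to G$, with finitely generated kernel $\pi$, that has a continuous homomorphism over $G$ to every covering.
\end{enumerate}
In \ref{F4}, one takes the product of the universal cover of $G_0$ and the universal topological central extensions of $G_1,\dots,G_s$. The latter exist and have finite kernel by the work of Prasad and Raghunathan \cite{PR}; see also \cite{Prasad}. The homomorphisms from these factors to a given covering combine to one on the product, since perfect subgroups that commute modulo the centre commute.

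We also use \emph{Mautner's lemma}: in a continuous isometric action, a point $y$ fixed by $a$ is fixed by every subgroup that $a$ contracts. Indeed, $u$ and $a^jua^{-j}$ move $y$ by the same distance.

Let $X:=\Gamma\backslash G$, with its invariant probability measure $\mu$. Part (i) of the next lemma is the only place where we use that $\Gamma$ has higher rank.

\begin{lemma}\label{ergodic}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Each $a_\alpha$ acts ergodically on $X$.
\item Word length with respect to $U^+\cup U^-$ is bounded on $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Mautner's lemma and \ref{F3}, a function in $L^2(X)$ fixed by $a_\alpha$ is fixed by $G$ or by $G'$. In the second case, since $G'$ is normal, its pullback to $G$ is left invariant under the dense subgroup $\Gamma G'$. In both cases it is constant.

(ii) Balls for the word length $|\cdot|$ are $\sigma$-compact, so by Baire's theorem $|\cdot|$ is bounded on compact sets. It is also invariant under conjugation by $A$. Let $w_1,\dots,w_q\in G$ represent the Weyl group. For $a\in A$ we have
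\[ a^q=\prod_j(aw_ja^{-1}w_j^{-1})\cdot\prod_jw_jaw_j^{-1}. \]
The first product has length at most $2\sum_j|w_j|$. The second lies in the compact group of Weyl invariant elements of $A$. So $|a^q|$ is bounded. By \ref{F1}, and since $q$-th powers are cocompact in $A$, we have $G=\Theta\cdot\{a^q\mid a\in A\}\cdot U^+$ for some compact set $\Theta$.
\end{proof}

For a countable set $S$, let $L^0(S)$ be the space of measurable maps $X\to S$ modulo null sets, with the separable metric $\mu\{x\mid k(x)\neq k'(x)\}$. Define the topological group
\[ \cG_r:=L^0(\GL_r(K))\rtimes G,\qquad(k,g)(k',g')=\bigl(x\mapsto k(x)k'(xg),\ gg'\bigr). \]
It acts by conjugation on $L^0(K^{r\times r})$. It also acts on $L^0(\Gr(K^r))$, where $\Gr$ denotes the set of all subspaces, by $((k,g)S)(x)=k(x)S(xg)$. Both actions are continuous and isometric, so Mautner's lemma applies to them, whatever the field $K$.

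\begin{definition}
A \emph{lift} of a closed subgroup $Q\subseteq G$ is a continuous homomorphism $\lambda:Q\to\cG_r$ of the form $\lambda(g)=(\lambda(\cdot,g),g)$.
\end{definition}

\begin{prop}\label{extend}
There is a constant $C_0=C_0(G)$ with the following property. Let $\lambda^\pm:P^\pm\to\cG_r$ be lifts that agree on $Z$, and let $H$ be the group generated by $\Sigma:=\lambda^+(U^+)\cup\lambda^-(U^-)$. Then there is a continuous surjective homomorphism $\psi:\tilde G\to H$ over $G$. Moreover, $\psi(\pi)$ is generated by at most $C_0$ elements, each a product of at most $C_0$ elements of $\Sigma$.
\end{prop}

As in Steinberg's work on central extensions \cite{Steinberg}, the point is that the relations coming from rank one subgroups hold up to central elements.

\begin{proof}
We write $\lambda$ for both lifts. Let $\cD$ be the centralizer of $\Sigma$ in $L^0(\GL_r(K))$. It is normalized by $\lambda(Z)$. The set on which two elements of $\cD$ agree is invariant under $U^\pm$, hence under $G$, so it has measure $0$ or $1$. Thus $\cD$ is discrete, closed and countable.

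\emph{Step 1: an element of $L^0(\GL_r(K))$ that commutes with some $\lambda(a_\alpha)$ lies in $\cD$.}
Let $\mathcal A$ be the $K$-vector space of elements of $L^0(K^{r\times r})$ fixed by $\lambda(a_\alpha)$. By Lemma~\ref{ergodic}(i), an element of $\mathcal A$ that vanishes on a set of positive measure is zero. So $\mathcal A$ is discrete. Since $K$ is countable, any $r^2+1$ elements of $\mathcal A$ satisfy one and the same nontrivial linear relation on a set of positive measure. So $\dim\mathcal A\leq r^2$.

By Mautner's lemma, $\lambda(N_\alpha^\pm)$ fixes $\mathcal A$ pointwise, and $\lambda(U_\alpha^\pm)$ and $\lambda(A)$ preserve $\mathcal A$ because they commute with $\lambda(a_\alpha)$. Hence $U^\pm$ acts continuously and linearly on the discrete finite-dimensional space $\mathcal A$. The kernel of this action is open and normalized by $A$. As $A$ contains an element contracting $U^\pm$, the kernel is all of $U^\pm$.

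\emph{Step 2: for $u\in U_\alpha^+$ and $v\in N_\alpha^-$ we have $\lambda(u)\lambda(v)\lambda(u)^{-1}=\lambda(uvu^{-1})$.}
Fix $u$, and put $k(v):=\lambda(u)\lambda(v)\lambda(u)^{-1}\lambda(uvu^{-1})^{-1}\in L^0(\GL_r(K))$. Conjugation by $\lambda(a_\alpha)^{-j}$ preserves the distance to $1$ and sends $k(v)$ to $k(a_\alpha^{-j}va_\alpha^j)$, which tends to $k(1)=1$. So $k(v)=1$.

\emph{Step 3: $H$ is a covering of $G$.}
Define a continuous map $\sigma:\Omega\to\cG_r$ by $\sigma(u^-zu^+):=\lambda(u^-)\lambda(z)\lambda(u^+)$. Let $\hat G$ be the set of all $\hat g=(k,g)\in\cG_r$ such that
\[ \sigma(gh)^{-1}\hat g\,\sigma(h)\in\cD\qquad\text{for all }h\in\Omega\cap g^{-1}\Omega. \]
Since $\cD$ is closed, it suffices to check this for a dense set of $h$. It follows that $\hat G$ is a group. It contains $\lambda(P^-)$, and it contains $\cD$ because each $\sigma(h)$ normalizes $\cD$.

We claim that $\lambda(u)\in\hat G$ for $u\in U_\alpha^+$. The elements $h=vlv'$ with $v\in N_\alpha^-$, $v'\in N_\alpha^+$ and $l,ul\in\Omega_\alpha$ are dense in $\Omega$. For these we have $uh=(uvu^{-1})(ul)v'$, so Step 2 gives
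\[ \sigma(uh)^{-1}\lambda(u)\sigma(h)=\lambda(v')^{-1}\bigl(\sigma(ul)^{-1}\lambda(u)\sigma(l)\bigr)\lambda(v'). \]
The middle factor lies over $1\in G$ and commutes with $\lambda(a_\alpha)$. By Step 1 it lies in $\cD$, and the claim follows.

By \ref{F2}, the projection $\hat G\to G$ is therefore surjective. Taking $h=1$ in the definition, we see that its fibre over $g\in\Omega$ is exactly $\sigma(g)\cD$. So $H\subseteq\hat G$, and the preimage of $\Omega$ is homeomorphic to $\Omega\times\cD$. Thus $\hat G$ is locally compact and second countable, and $\hat G\to G$ is a local homeomorphism with kernel $\cD$.

A $\sigma$-compact subgroup of $\hat G$ that surjects onto $G$ has countable index, so it is open by Baire's theorem. This applies to $H$. Since $H$ centralizes $\cD$, it is a covering of $G$.

\emph{Step 4: the map $\psi$.}
By \ref{F4} there is a continuous homomorphism $\psi:\tilde G\to H$ over $G$, and by the previous paragraph its image is open. Let $u\in U^\pm$, let $a\in A$ contract $U^\pm$, and choose $\hat a\in\psi(\tilde G)$ over $a$. Then $\hat a\in\lambda(a)\cD$, so $\hat a^j\lambda(u)\hat a^{-j}=\lambda(a^jua^{-j})$. This lies in $\psi(\tilde G)$ for large $j$, and hence so does $\lambda(u)$. Thus $\psi$ is surjective.

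Finally, fix finitely many generators of $\pi$, and write each as a product of commutators $[\tilde g,\tilde h]$ in $\tilde G$. Write the images in $G$ of all these $\tilde g,\tilde h$ as words in $U^+\cup U^-$. These choices depend only on $G$. Since $H\to G$ is central, $\psi([\tilde g,\tilde h])$ equals the commutator of the corresponding words in $\Sigma$. This gives $C_0$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We may assume that $c\geq1$. We may also assume that $K$ is countable, by passing to the subfield generated by the entries of the matrices $f(x)$. Put $n':=n+6c$ and regard $f$ as a map to $\GL_{n'}(K)$. We write $O_G(c)$ when the implied constant may depend on $G$.

Choose a Borel map $\tau:G\to\Gamma$ with $\tau(\gamma g)=\gamma\tau(g)$, and define
\[ \varphi:X\times G\to\GL_{n'}(K),\qquad\varphi(\Gamma g,h):=f(\tau(g)^{-1}\tau(gh)). \]
For all $x,g,h$ we have
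\begin{equation}\label{eq:phi}
\rk(\varphi(x,gh)-\varphi(x,g)\varphi(xg,h))\leq c,\qquad\rk(\varphi(x,1)-1)\leq c.
\end{equation}
We first produce the input for Proposition~\ref{extend}. The comparison over $Z$ in the following proof is a measurable relative of the fact that almost invariant subspaces are close to invariant ones; see \cite{KP}.

\begin{prop}\label{match}
There are an integer $r\geq n'-O(c)$, lifts $\lambda^\pm:P^\pm\to\cG_r$ that agree on $Z$, and a measurable family of injective linear maps $i(x):K^r\to K^{n'}$, such that for each $h\in P^\pm$ and almost all $x\in X$,
\[ \rk\bigl(\varphi(x,h)i(xh)-i(x)\lambda^\pm(x,h)\bigr)=O(c). \]
\end{prop}

\begin{proof}
Let $P$ be one of $P^\pm$. Apply Proposition~\ref{cocycle} to the original map $f:\Gamma\to\GL_n(K)$ and $B=G/P$, and put $\theta(g):=\beta(\tau(g)^{-1},gP)$. For $h\in P$, the cocycle identity gives
\[ \theta(g)\theta(gh)^{-1}=\beta\bigl(\tau(g)^{-1}\tau(gh),\tau(gh)^{-1}gP\bigr). \]
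The right-hand side depends only on $\Gamma g$ and $h$, and is within rank $O(c)$ of $\varphi(\Gamma g,h)$. The left-hand side shows that it defines a homomorphism $P\to\cG_{n'}$. This homomorphism is continuous, because the right translates of $\theta$ vary continuously in measure on the set $\tau^{-1}(1)$ of finite Haar measure. We thus have lifts $\nu^\pm:P^\pm\to\cG_{n'}$ with
\begin{equation}\label{eq:nu}
\rk(\nu^\pm(x,h)-\varphi(x,h))=O(c).
\end{equation}

They need not agree on $Z$. For $z\in Z$, let $\nu(x,z):=\nu^+(x,z)\oplus\nu^-(x,z)$ act on $K^{n'}\oplus K^{n'}$. Let $\Gr$ be the countable set of subspaces of this space, and $\Delta\in\Gr$ the diagonal. The group $Z$ acts on $L^\infty(X\times\Gr)$ by
\[ (z\delta)(x,S):=\delta(xz,\nu(x,z)^{-1}S), \]
and this action is dual to a continuous isometric action on $L^1(X\times\Gr)$. Put $\delta_0(x,S):=-d(S,\Delta)$. Each translate $(z\delta_0)(x,S)=-d(S,\nu(x,z)\Delta)$ is supermodular in $S$, and differs from $\delta_0$ by $O(c)$, by \eqref{eq:nu} and \eqref{eq:graph}. Both properties pass to the weak-$*$ closed convex hull of the orbit of $\delta_0$. This hull is compact, so by amenability of $Z$ it contains a fixed point $\delta$.

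Let $T(x)$ be the largest maximizer of $\delta(x,\cdot)$, as in Lemma~\ref{max}. Then $T$ is measurable, $d(T(x),\Delta)=O(c)$, and $\nu(x,z)T(xz)=T(x)$ for each $z\in Z$ and almost all $x$.

Let $N^\pm(x)\subseteq D^\pm(x)\subseteq K^{n'}$ be the intersections of $T(x)$ with the two summands and its projections to them. By \eqref{eq:exact}, $\dim N^\pm(x)$ and $\codim D^\pm(x)$ are $O(c)$. As points of $L^0(\Gr(K^{n'}))$, both $N^\pm$ and $D^\pm$ are fixed by $\nu^\pm(Z)$. By Mautner's lemma they are fixed by $\nu^\pm(P^\pm)$. Moreover, the two projections give $Z$-equivariant isomorphisms
\[ D^+(x)/N^+(x)\ \cong\ T(x)/(N^+(x)\oplus N^-(x))\ \cong\ D^-(x)/N^-(x). \]
Since $Z$ acts ergodically on $X$, the dimension $r\geq n'-O(c)$ of these spaces is almost everywhere constant.

Measurably choose linear maps $(i^+(x),i^-(x)):K^r\to T(x)$ that induce isomorphisms onto the middle quotient. Then $i^\pm(x)$ identifies $K^r$ with $D^\pm(x)/N^\pm(x)$. Under these identifications, the $\nu^\pm$ induce lifts $\lambda^\pm:P^\pm\to\cG_r$ that agree on $Z$. By construction,
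\[ \nu^\pm(x,h)i^\pm(xh)-i^\pm(x)\lambda^\pm(x,h) \]
has image in $N^\pm(x)$, so it has rank $O(c)$. Also $\rk(i^+(x)-i^-(x))\leq d(T(x),\Delta)=O(c)$. In view of \eqref{eq:nu}, we can take $i:=i^+$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Take $r,\lambda^\pm,i$ from Proposition~\ref{match}, and then $\Sigma,H,\psi$ from Proposition~\ref{extend}. For $\hat g=(k,g)\in\cG_r$ put
\[ \|\hat g\|:=\esssup_{x\in X}\ \rk\bigl(\varphi(x,g)i(xg)-i(x)k(x)\bigr). \]
By \eqref{eq:phi} we have $\|\hat g\hat h\|\leq\|\hat g\|+\|\hat h\|+c$, and $\|\cdot\|$ is $O(c)$ on $\Sigma$. So the generators $k_1,\dots,k_t$ of $\psi(\pi)$ from Proposition~\ref{extend}, where $t\leq C_0$, have $\|k_j\|=O_G(c)$. They lie over $1\in G$, and $i(x)$ is injective, so $\rk(k_j(x)-1)=O_G(c)$ almost everywhere. Hence
\[ F(x):=\bigcap_j\ker(k_j(x)-1)\subseteq K^r \]
has codimension $O_G(c)$. The $k_j$ are central in $H$, so $H$ fixes $F$. In particular the dimension $r'\geq n'-O_G(c)$ of $F(x)$ is almost everywhere constant.

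Measurably identify each $F(x)$ with $K^{r'}$, and let $i'(x):K^{r'}\to K^{n'}$ be the restriction of $i(x)$. The action of $\tilde G$ on $F$ through $\psi$ is trivial on $\pi$, so it defines a lift $\chi:G\to\cG_{r'}$ of the whole group $G$. By Lemma~\ref{ergodic}(ii), over each $g\in G$ there is an element $\hat g\in H=\psi(\tilde G)$ with $\|\hat g\|=O_G(c)$, and this element acts on $F$ as $\chi(g)$. So for each $g\in G$ and almost all $x$,
\begin{equation}\label{eq:chi}
\rk\bigl(\varphi(x,g)i'(xg)-i'(x)\chi(x,g)\bigr)=O_G(c).
\end{equation}

It remains to return from $G$ to $\Gamma$. Choose a jointly measurable version of $\chi$, and put $\Phi(g,h):=\chi(\Gamma g,g^{-1}h)$. Then $\Phi(g,h)\Phi(h,l)=\Phi(g,l)$ for almost all $(g,h,l)\in G^3$. By Fubini's theorem we can fix $l$ such that $\eta(g):=\Phi(g,l)$ satisfies $\Phi(g,h)=\eta(g)\eta(h)^{-1}$ almost everywhere. As $\Phi(\gamma g,\gamma h)=\Phi(g,h)$ for $\gamma\in\Gamma$, the matrix $\eta(\gamma g)^{-1}\eta(g)$ is almost everywhere equal to a constant $\rho_0(\gamma)$. It follows that $\rho_0:\Gamma\to\GL_{r'}(K)$ is a homomorphism, and that almost everywhere
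\[ \Phi(g,\gamma h)=\eta(g)\rho_0(\gamma)\eta(h)^{-1}. \]

Since $\Gamma$ is countable, we can choose $g,h\in\tau^{-1}(1)$ such that, for all $\gamma$, this identity holds and \eqref{eq:chi} holds at $(\Gamma g,g^{-1}\gamma h)$. At that point $\varphi$ takes the value $f(\gamma)$. So the injective maps $I:=i'(\Gamma g)\eta(g)$ and $J:=i'(\Gamma h)\eta(h)$ satisfy
\[ \forall\gamma\in\Gamma:\qquad\rk(f(\gamma)J-I\rho_0(\gamma))=O_G(c). \]
Taking $\gamma=1$ gives $\rk(J-I)=O_G(c)$, and hence $\rk(f(\gamma)I-I\rho_0(\gamma))=O_G(c)$ for all $\gamma$. Let $\rho$ act on $\im I$ through $\rho_0$, and trivially on a complement of $\im I$ in $K^{n'}$. This complement has dimension $O_G(c)$, so $\rk(f(\gamma)-\rho(\gamma))=O_G(c)$ for all $\gamma\in\Gamma$.
\end{proof}

\section{Rank one lattices are not stable}\label{sec:rankone}

For free groups, the counterexamples in \cite{Rolli,BC,Bachner} are built from the exponents in a reduced word. We replace exponents by lengths of projections to the translates of an axis. Since we work with ranks, coarse equalities between these lengths would not be enough. The exact equalities that we need are provided by Bestvina, Bromberg, Fujiwara and Sisto \cite{BBFS}.

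Let $\Gamma$ be as in Theorem~\ref{converse}. Its acylindrically hyperbolic quotient acts on a hyperbolic space with a loxodromic WPD element; let $h\in\Gamma$ be a preimage of that element. The translates of its axis $Y_0$, with nearest point projections, satisfy the projection axioms of \cite{BBF}; see also \cite[Section 4.5]{DGO}. By \cite[Theorem 4.1]{BBFS}, the projections can be perturbed equivariantly, by a bounded amount, so as to give the following data: a transitive $\Gamma$-set $\mathbf Y\ni Y_0$ with more than one element, a constant $\theta>0$, and $\Gamma$-invariant numbers $d_Y(X,Z)\in[0,\infty)$, for $X,Z\in\mathbf Y\setminus\{Y\}$, such that:
\begin{enumerate}[label=(P\arabic*)]
\item $d_Y$ is symmetric, satisfies the triangle inequality, and $d_Y(X,X)\leq\theta$;
\item\label{P2} if $d_Y(X,Z)>\theta$, then $X\sim_ZY$, by which we mean $d_Z(X,\cdot)=d_Z(Y,\cdot)$;
\item for given $X,Z$, only finitely many $Y$ have $d_Y(X,Z)>\theta$;
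\item\label{P4} $hY_0=Y_0$, and $d_{Y_0}(X,h^kZ)\to\infty$ as $k\to\infty$, for all $X,Z\neq Y_0$.
\end{enumerate}
For real $t>2\theta$, let $F_t(X,Z)\in\ZZ/2\ZZ$ be the parity of the number of $W\neq X,Z$ with $d_W(X,Z)=t$. The next lemma follows the analysis of triangles in \cite[Section 3]{BBFS}.

\begin{lemma}\label{triangle}
For all $X,Y,Z\in\mathbf Y$, there are at most $27$ values of $t$ with $F_t(X,Y)+F_t(Y,Z)\neq F_t(X,Z)$.
\end{lemma}

\begin{proof}
Call $W\notin\{X,Y,Z\}$ \emph{good} if the numbers $d_W(X,Y)$, $d_W(Y,Z)$, $d_W(X,Z)$ are all at most $2\theta$, or if two of them are equal and the third is at most $\theta$. For each $t$, a good $W$ is counted an even number of times in the three terms together. If $W$ is not good, then after one of the six permutations of $X,Y,Z$ we have
\[ d_W(X,Z)>2\theta\qquad\text{and}\qquad d_W(X,Y)>\theta. \]

We claim that of any two distinct elements $W_0,W_1$ satisfying these inequalities, one is good. If $d_{W_0}(X,W_1)\leq\theta$, then $d_{W_0}(Z,W_1)>\theta$, so $d_{W_1}(X,W_0)=d_{W_1}(X,Z)>\theta$ by \ref{P2}. After swapping if necessary, we may thus assume that $d_{W_0}(X,W_1)>\theta$. Then $X\sim_{W_1}W_0$, so $d_{W_1}(Y,W_0)$ and $d_{W_1}(Z,W_0)$ both exceed $\theta$. Hence $Y\sim_{W_0}W_1\sim_{W_0}Z$, and $W_0$ is good.

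So at most nine elements of $\mathbf Y$, including $X,Y,Z$, fail to be good. Each of them affects at most three values of $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{converse}]
Let $S$ be a finite generating set of $\Gamma$, and pick $b\in S$ with $bY_0\neq Y_0$. Choose $t_0\geq2\theta$ such that $d_W(Y_0,sY_0)\leq t_0$ for all $s\in S$ and all $W\neq Y_0,sY_0$. By \ref{P4} there are $k_1,\dots,k_n$ such that the numbers $t_j:=d_{Y_0}(b^{-1}Y_0,h^{k_j}bY_0)$ satisfy $t_0<t_1<\dots<t_n$. Define
\[ f(g):=\bigl(F_{t_j}(Y_0,gY_0)\bigr)_{j=1}^n\in(\ZZ/2\ZZ)^n\subseteq\GL_{2n}(K), \]
where the $j$-th factor acts by swapping the $j$-th pair of basis vectors. On this subgroup the rank metric is the Hamming metric. So $f$ is a $27$-quasihomomorphism by Lemma~\ref{triangle}, and $f(s)=1$ for all $s\in S$.

Put $g_1:=b$, $g_{j+1}:=g_jh^{k_j}b$, and $Y_j:=g_jY_0$ for $1\leq j\leq n+1$. Each pair $(Y_j,Y_{j+1})$ is a translate of $(Y_0,bY_0)$, and $d_{Y_j}(Y_{j-1},Y_{j+1})=t_j$. By \ref{P2} and induction on $l-i$, we get $d_{Y_j}(Y_i,Y_l)=t_j$ whenever $i<j<l$, and the $Y_j$ are distinct.

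Let $W$ be different from all $Y_j$. For $1\leq j\leq n$, one of $d_{Y_j}(Y_0,W)$ and $d_{Y_j}(Y_{n+1},W)$ exceeds $\theta$, so $Y_j\sim_WY_0$ or $Y_j\sim_WY_{n+1}$. Take the largest $j\in\{0,\dots,n\}$ with $Y_j\sim_WY_0$. Then $Y_{j+1}\sim_WY_{n+1}$, and
\[ d_W(Y_0,Y_{n+1})=d_W(Y_j,Y_{j+1})\leq t_0. \]
So each $t_j$ with $j\geq 1$ occurs exactly once among the projection distances of $Y_0$ and $Y_{n+1}$. This means that $\rk(f(g_{n+1})-1)=n$.

Now let $\rho$ be a homomorphism with $\rk(f(g)-\rho(g))\leq r$ for all $g$. Then $\rk(\rho(s)-1)\leq r$ for $s\in S$, so $\rho$ is trivial on a subspace of codimension at most $|S|r$. Evaluating at $g_{n+1}$ gives $n\leq(|S|+1)r$. So we can take $\varepsilon=1/(|S|+1)$.
\end{proof}

\end{document}
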